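\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\inte}{\operatorname{int}}

\title{Non-existence of natural homeomorphic extensions\\ for real and complex balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
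We prove that in high dimensions no conformally natural rule extends boundary
homeomorphisms to homeomorphisms of the ball. For every \(m\ge6\) we construct
a bi-Lipschitz homeomorphism of \(S^{m-1}\) which commutes with a discrete
M\"obius group and has no injective continuous extension commuting with that
group. Hence the equivariant quasiconformal extension problem has a negative
answer in these dimensions. For general boundary homeomorphisms the same
failure occurs in the real ball of dimension five, and in the complex ball
\(\B^n\) with its holomorphic automorphisms for every \(n\ge4\).

For \(m\ge6\) we also construct two discrete M\"obius groups which are
quasiconformally conjugate on the sphere but are not topologically conjugate on
the closed ball. Finally, we show that a continuous natural rule must lose
injectivity on an open set of smooth diffeomorphisms.
\end{abstract}

\section{Introduction}

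By the theorem of Douady and Earle \cite{DE}, homeomorphisms of the circle can
be extended to homeomorphisms of the disk by a rule that respects M\"obius
changes of coordinates in source and target. Their barycentric rule makes sense
in all dimensions \cite{DE,Petersen}. Kalaj, Gjokaj and Ja\'cimovi\'c
\cite{KGJ} recently studied it in the complex ball. They showed that it gives a
diffeomorphism when the boundary distortion is small, and that in general it
need not be injective. One would like to know whether some better rule restores
injectivity. We show that in high dimensions none does.

Write
\[
        \B^m_\R=\{z\in\R^m:|z|<1\},\qquad \B^n=\{z\in\C^n:|z|<1\}.
\]
The first ball carries the action of its M\"obius group, and the second that of
the group \(\Aut(\B^n)\) of holomorphic automorphisms. An \emph{extension} of a
boundary homeomorphism \(f\) is a continuous self-map of the closed ball with
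boundary values \(f\). A rule \(E\) assigning an extension to each map in some
class is \emph{natural} if
\begin{equation}\label{natural}
        E(A\circ f\circ B)=A\circ E(f)\circ B
\end{equation}
for all \(A,B\) in the relevant group. No continuity in \(f\) is assumed.

A principal use of \eqref{natural} is that a conjugacy between two discrete
groups on the sphere extends to a conjugacy on the ball. The \emph{equivariant
extension problem} asks for this consequence alone: if a quasiconformal map of
\(S^{m-1}\) conjugates one discrete M\"obius group to another, does it extend to
a quasiconformal conjugacy of \(\B^m_\R\)? For the trivial group the answer is
yes, by Tukia and V\"ais\"al\"a \cite{TV}; see Xie \cite{Xie} for the complex
ball. For arbitrary groups the answer is yes when \(m=2\), with quasisymmetric
boundary maps \cite{Tukia,DE}. It is also yes when \(m=3\), by work of Thurston
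and Reimann \cite{Reimann}, \cite[Appendix~B]{McMullen}. In higher dimensions
Tukia \cite{Tukia} obtained a positive answer for dilatation close to one. To
our knowledge the general case has remained open since then.

Our main result gives a negative answer. The group is generated by two
involutions, and the obstruction is topological.

\begin{theorem}[Failure of equivariant extension]\label{thm-main}
Let \(m\ge6\). There are M\"obius involutions \(A_0,A_1\) of \(\B^m_\R\),
generating a discrete infinite dihedral group \(\Gamma\), and an
orientation-preserving bi-Lipschitz homeomorphism \(f\) of \(S^{m-1}\) with the
following properties.
\begin{enumerate}
\item The map \(f\) commutes with \(\Gamma\) and is a smooth diffeomorphism
outside two points.
\item For every extension \(F\) of \(f\) commuting with \(\Gamma\), there is
\(z\in\B^m_\R\) such that
\[
        A_1z\ne z,\qquad F(A_1z)=F(z).
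\]
\end{enumerate}
In particular, \(E(f)\) is non-injective for every natural rule \(E\). If
\(m\ge7\), then \(A_0\) and \(A_1\) can be taken orientation-preserving.
\end{theorem}

The last assertion about \(E(f)\) holds because \eqref{natural} and
\(A_if=fA_i\) give \(A_iE(f)=E(f)A_i\). The rules of \cite{DE} and \cite{KGJ}
are defined on all boundary homeomorphisms. For that class we can treat one more
real dimension, and also the complex ball.

\begin{theorem}[Dimension five and the complex ball]\label{thm-complex}
Let \(\B=\B^5_\R\), or let \(\B=\B^n\) with \(n\ge4\). There are a discrete
infinite dihedral group \(\Gamma\), consisting of M\"obius maps in the first
case and of holomorphic automorphisms in the second, and a homeomorphism \(f\)
of \(\partial\B\) commuting with \(\Gamma\), such that no extension of \(f\)
commuting with \(\Gamma\) is injective in \(\B\). Thus no natural rule extends
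all homeomorphisms of \(\partial\B\) to homeomorphisms.
\end{theorem}

These theorems concern a prescribed boundary conjugacy. One could still hope
that quasiconformally conjugate groups are conjugate on the ball by some other
map. This is also false.

\begin{theorem}[Inequivalent Kleinian groups]\label{thm-groups}
Let \(m\ge6\). There are infinitely generated discrete M\"obius groups
\(\Gamma_1,\Gamma_2\) of \(\B^m_\R\) which are conjugate by a quasiconformal map
of \(S^{m-1}\), but are not conjugate by any homeomorphism of the closed ball.
In particular, the hyperbolic orbifolds \(\B^m_\R/\Gamma_1\) and
\(\B^m_\R/\Gamma_2\) are neither quasiconformally nor bi-Lipschitz equivalent.
\end{theorem}

For rules depending continuously on the boundary map, the failure is not
confined to symmetric or non-smooth data.

\begin{theorem}[Smooth boundary maps]\label{thm-smooth}
Let \(m\ge6\), and let \(E\) be a natural rule defined on the bi-Lipschitz
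homeomorphisms of \(S^{m-1}\). Suppose that \(E(g_k)\to E(g)\) uniformly
whenever \(g_k\to g\) uniformly with bounded bi-Lipschitz constants. Then
\(E(g)\) is non-injective for all \(g\) in a non-empty \(C^1\)-open set of
smooth diffeomorphisms.
\end{theorem}

All four theorems rest on one invariant. The fixed sets of \(A_0\) and \(A_1\)
in the closed ball are two parallel disks, of dimension \(b\) and codimension
\(j+1\), and an equivariant extension must preserve both. We define a class
\[
        \lambda(f)\in\pi_b(S^j)
\]
which measures how far \(f\) forces these disks to link. We then realize
non-zero classes by twisting along a sphere that surrounds both disks, and along
all of its translates. High dimension is needed to make the translates disjoint.

The ingredients have topological precedents. Our obstruction separates
equivariant maps from isovariant ones, that is, those preserving stabilizers.
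Straus and Browder showed that this distinction largely disappears for homotopy
equivalences when fixed sets have less than half the ambient dimension, in the
sense of the gap hypothesis; see \cite{Schultz}. Our fixed sets lie outside that
range. Large fixed sets and infinite dihedral subgroups are known sources of
exotic group actions \cite{Weinberger,CDK}, whereas all actions here are
isometric. The twist is of the type used by Milnor \cite{MilnorSpheres}, and the
surgery construction is modelled on the barbell diffeomorphisms of Budney and
Gabai \cite{BG}. The non-existence theorem of Epstein and Markovic \cite{EM}
concerns a different requirement, namely that the rule respect composition.

Section~2 introduces the group and the invariant. Section~3 constructs the
boundary maps and proves Theorems~\ref{thm-main} and~\ref{thm-complex}.
Section~4 proves Theorems~\ref{thm-groups} and~\ref{thm-smooth}, and ends with
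the cases left open.

\section{Preliminaries and the linking invariant}

\subsection{The dihedral group}

Let \(\B\) be either ball, let \(m\) be its real dimension, and put
\(S=\partial\B\). In the real case we work in the projective model. It is
obtained from the conformal model by conjugating with the homeomorphism
\(z\mapsto2z/(1+|z|^2)\) of \(\overline\B\), which is the identity on \(S\). This
change affects none of the statements to be proved.

In both cases the maps
\[
        T_t(z_1,z')=\frac{(z_1\cosh t+\sinh t,\ z')}{z_1\sinh t+\cosh t},
        \qquad t\in\R,
\]
form a one-parameter group of automorphisms. Split the real coordinates as
\[
        z=(u,v)\in\R^{j+1}\times\R^b,\qquad m=j+1+b,\qquad
        j\in\{2,3\},\quad b\ge j.
\]
In the complex case we always take \(j=3\) and \(u=(z_1,z_2)\). Then
\(A(u,v)=(-u,v)\) is an automorphism, and \(AT_tA=T_{-t}\). For \(k\in\Z\) put
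\[
        A_k=T_kAT_{-k}=T_{2k}A,\qquad
        \Gamma=\langle A_0,A_1\rangle=\{T_{2k},A_k:k\in\Z\}.
\]
The group \(\Gamma\) is discrete and isomorphic to \(\Z/2*\Z/2\). It preserves
orientation when \(j=3\).

The fixed set of \(A_k\) in \(\overline\B\) is the \(b\)-disk
\[
        P_k=T_kP_0=\{(u,v)\in\overline\B:u=p_k\},\qquad p_k=(\tanh k)e_1.
\]
We write \(C_k=P_k\cap S\). Note that
\begin{equation}\label{permute}
        T_{2l}C_k=C_{k+2l},\qquad A_lC_k=C_{2l-k}.
\end{equation}
Thus \(\Gamma\) preserves the parity of \(k\), and the stabilizer of \(C_k\) is
\(\{\Id,A_k\}\). Set
\[
        \Omega=S\setminus\{\pm e_1\},\qquad
        X=\Omega\setminus\bigcup_kC_k,\qquad
        h(z)=\frac12\log\frac{|1+z_1|}{|1-z_1|}.
\]
The function \(h:\Omega\to\R\) is proper, \(h\circ T_t=h+t\), and
\(h\circ A=-h\). Hence \(\Gamma\) acts properly discontinuously and cocompactly
on \(\Omega\). It acts freely on \(X\), so \(X\to X/\Gamma\) is a covering of
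smooth manifolds of dimension \(j+b\).

\begin{lemma}[Regularity at the limit points]\label{lem-regular}
A homeomorphism \(f\) of \(\Omega\) commuting with \(\Gamma\) extends to a
homeomorphism of \(S\) fixing \(\pm e_1\). In the real case, if \(f\) is a
diffeomorphism of \(\Omega\), then it is bi-Lipschitz on \(S\).
\end{lemma}

\begin{proof}
The function \(h\circ f-h\) is continuous and \(T_2\)-invariant, hence bounded.
This gives the first assertion.

In the real case \(T_t|_S\) is conformal with factor
\(|T_t'(z)|=(z_1\sinh t+\cosh t)^{-1}\). Therefore, for each compact
\(Q\subset\Omega\),
\begin{equation}\label{distortion}
        \sup\bigl\{|\gamma'(x)|/|\gamma'(y)|:\gamma\in\Gamma,\ x,y\in Q\bigr\}
        <\infty.
\end{equation}
Since \(\|df_{\gamma x}\|=\|df_x\|\,|\gamma'(f(x))|/|\gamma'(x)|\),
cocompactness and \eqref{distortion} show that \(df\) is bounded on \(\Omega\).
The same holds for \(f^{-1}\). Integrate along geodesic arcs avoiding
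\(\pm e_1\), and use continuity.
\end{proof}

\subsection{Degrees around the fixed sets}

Define
\[
        \rho_k:\overline\B\setminus P_k\to S^j,\qquad
        \rho_k(u,v)=\frac{u-p_k}{|u-p_k|}.
\]
For a \(j\)-cycle \(c\) in \(S\setminus C_k\), let \(d_k(c)\in\Z\) be the degree
of \(\rho_k\) on \(c\). The sphere
\[
        \Sigma=\{(u,0):|u|=1\}
\]
satisfies \(d_k(\Sigma)=1\) for all \(k\). The space
\(S\setminus C_k=T_k(S\setminus C_0)\) is homeomorphic to \(S^j\times\R^b\), so
\(d_k:H_j(S\setminus C_k)\to\Z\) is an isomorphism. Consequently, for every
homeomorphism \(g\) of \(S\),
\begin{equation}\label{transport}
        d_l(gc)=\pm d_k(c)\qquad\text{if } gC_k=C_l.
\end{equation}

Let \(e\) be the unit vector of the positive real \(z_2\)-axis, viewed in
\(\R^{j+1}\). Consider the half-ball and hemisphere
\[
        H=\{(te,v)\in\overline\B:t\ge0\},\qquad D=H\cap S.
\]
The set \(H\) is a \((b+1)\)-cell, and
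\begin{equation}\label{half-ball}
        \partial H=P_0\cup D,\qquad H\cap P_k=\varnothing\quad(k\ne0).
\end{equation}
We parametrize \(D\) by the closed unit ball \(\D^b\subset\R^b\), using
\[
        \delta(v)=\bigl(\sqrt{1-|v|^2}\,e,\ v\bigr).
\]
The open hemisphere \(D^\circ=D\setminus C_0\) is the fiber over \(e\) of the
submersion \(\rho_0:S\setminus C_0\to S^j\). Hence intersection numbers with it
are given by
\begin{equation}\label{intersection}
        c\cdot D^\circ=\pm d_0(c).
\end{equation}

\subsection{The obstruction}

\begin{definition}
A homeomorphism \(f\) of \(S\) is \emph{admissible} if it commutes with
\(\Gamma\) and fixes \(C_0\) pointwise. Such a map preserves \(C_1\), so
\(\rho_1\circ f\circ\delta\) is defined on \(\D^b\). It equals \(-e_1\) on
\(\partial\D^b\). The \emph{linking invariant} of \(f\) is
\[
        \lambda(f)=[\rho_1\circ f\circ\delta]\in\pi_b(S^j).
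\]
\end{definition}

\begin{proposition}[Linking obstruction]\label{prop-obstruction}
Let \(f\) be admissible.
\begin{enumerate}
\item If there is a continuous map \(F:H\to\overline\B\setminus P_1\) with
\(F|_D=f|_D\) and \(F(P_0)\subset P_0\), then \(\lambda(f)=0\). In particular,
\(\lambda(\Id)=0\).
\item If \(\lambda(f)\ne0\) and \(F\) is an extension of \(f\) commuting with
\(\Gamma\), then \(F(A_1z)=F(z)\) for some \(z\in\B\) with \(A_1z\ne z\).
\end{enumerate}
\end{proposition}

\begin{proof}
Since \(\rho_1=-e_1\) on \(P_0\), the maps
\[
        v\longmapsto\rho_1\Bigl(F\bigl(t\sqrt{1-|v|^2}\,e,\ v\bigr)\Bigr),
        \qquad 0\le t\le1,
\]
form a homotopy relative to \(\partial\D^b\) from a constant to
\(\rho_1\circ f\circ\delta\). This proves (1).

In (2), \(F(P_0)\subset P_0\) because \(F\) commutes with \(A_0\). By (1) there
is \(z\in H\) with \(F(z)\in P_1\). It is an interior point of \(\B\), since
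\(f(D)\) misses \(C_1\). By \eqref{half-ball} we have \(A_1z\ne z\), while
\(F(A_1z)=A_1F(z)=F(z)\).
\end{proof}

\subsection{Results from topology}

We use general position as in \cite{Hirsch}. In particular, a map of a closed
\(j\)-manifold into a manifold of dimension at least \(2j+1\) is homotopic to an
embedding transverse to a given closed submanifold. We also use the fact that a
stably trivial vector bundle of rank greater than \(j\) over \(S^j\) is trivial.
Beyond this we need two results.

\begin{enumerate}
\item[(T1)] The group \(\pi_b(S^3)\) is non-zero for every \(b\ge3\). This is
\cite[Theorem~1]{IMW}, combined with the isomorphism
\(\pi_b(S^3)\to\pi_b(S^2)\) induced by the Hopf map for \(b\ge3\).

\item[(T2)] Let \(W\) be a compact smooth \(h\)-cobordism with fundamental group
\(\Z/2*\Z/2\), with a given product structure over the boundary of its base.
This structure extends to a smooth product structure on \(W\) if
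\(\dim W\ge6\), and to a topological one if \(\dim W=5\).
\end{enumerate}

For (T2), note that the Whitehead group of \(\Z/2*\Z/2\) vanishes
\cite{Stallings}. The smooth statement is then the \(s\)-cobordism theorem
\cite{MilnorTorsion}. The five-dimensional statement is
\cite[Theorem~7.1A]{FQ}, which applies because the group is virtually cyclic. We
use (T2) only for \(m=5\) and for the orientation-preserving example with
\(m=7\).

\section{Proofs of the non-extension theorems}

\subsection{The equivariant twist}

Throughout this subsection \(b>j\). The sets \(\gamma D^\circ\),
\(\gamma\in\Gamma\), are pairwise disjoint. Indeed, \(D^\circ\) and
\(AD^\circ\) are opposite open hemispheres in \(\{h=0\}\), and their images under
\(T_{2k}\) lie in \(\{h=2k\}\). Their union \(\mathcal D\) is a
\(\Gamma\)-invariant submanifold which is closed in \(X\).

\begin{lemma}[A tube with disjoint translates]\label{lem-tube}
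There is a smooth embedding \(\iota:S^j\times\D^b\to X\), with image \(U\) and
core \(s=\iota(\cdot,0)\), such that:
\begin{enumerate}
\item the sets \(\gamma U\), \(\gamma\in\Gamma\), are pairwise disjoint;
\item \(d_0(s)=d_1(s)=1\), and \(d_k(s)=0\) for all other \(k\);
\item \(U\cap\mathcal D\) is a finite union of fibers
\(\iota(\{x\}\times\D^b)\).
\end{enumerate}
\end{lemma}

\begin{proof}
For \(x\in S^j\) let \(u(x)=\frac12(p_1+x)\). This round sphere lies in the open
unit ball of \(\R^{j+1}\). It encloses \(p_0\) and \(p_1\). All other \(p_k\) lie
outside it, since \(2\tanh2-\tanh1>1\) and \(3\tanh1>1\). Fix a unit vector
\(v_0\in\R^b\). Then
\[
        x\longmapsto\bigl(u(x),\sqrt{1-|u(x)|^2}\,v_0\bigr)
\]
maps \(S^j\) into \(X\) with the degrees required in (2).

Project this map to \(X/\Gamma\), which has dimension \(j+b\ge2j+1\). Deform the
projection to an embedding transverse to \(\mathcal D/\Gamma\), and lift the
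homotopy. We obtain an embedding \(s:S^j\to X\) which satisfies (2) and has
pairwise disjoint translates.

The normal bundle of \(s\) is stably trivial, because \(S^j\) and \(S\) are
stably parallelizable. Its rank is \(b>j\), so it is trivial. The projected
sphere meets \(\mathcal D/\Gamma\) in finitely many points. Choose a Riemannian
metric on \(X/\Gamma\) in which, near those points, the two submanifolds are
orthogonal Euclidean coordinate planes. A sufficiently thin normal tube lifts to
the required \(U\).
\end{proof}

By (T1), choose a smooth map \(\beta\) from \(\D^b\) to the unit quaternions,
equal to \(1\) near \(\partial\D^b\), which represents a non-zero element of
\(\pi_b(S^3)\). Define \(\alpha:\D^b\to SO(j+1)\) by
\[
        \alpha(y)x=\beta(y)x\quad(j=3),\qquad
        \alpha(y)x=\beta(y)x\beta(y)^{-1}\quad(j=2),
\]
where \(S^2\) is the sphere of imaginary unit quaternions. The class
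\[
        \theta=[\,y\mapsto\alpha(y)x\,]\in\pi_b(S^j)
\]
does not depend on \(x\); base points may be ignored since \(S^j\) is simply
connected. It is either \([\beta]\) or the image of \([\beta]\) under the Hopf
map. Thus \(\theta\ne0\).

Let \(\tau\) be the diffeomorphism of \(U\) given by
\(\tau(\iota(x,y))=\iota(\alpha(y)x,y)\). It is the identity near
\(\partial U\). Set
\begin{equation}\label{twist}
        f=\gamma\tau\gamma^{-1}\ \text{ on }\gamma U\quad(\gamma\in\Gamma),
        \qquad f=\Id\ \text{ elsewhere}.
\end{equation}
The sets \(\gamma U\) are disjoint and locally finite in \(\Omega\). Hence \(f\)
is an orientation-preserving diffeomorphism of \(\Omega\) commuting with
\(\Gamma\). By Lemma~\ref{lem-regular} it is admissible, and in the real case it
is bi-Lipschitz.

\begin{proposition}[Invariant of the twist]\label{prop-twist}
The map \eqref{twist} satisfies \(\lambda(f)=\pm\theta\ne0\).
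\end{proposition}

\begin{proof}
Only finitely many sets \(\gamma U\) meet the compact set \(D\subset\Omega\). By
Lemma~\ref{lem-tube}(3), the set \(\delta^{-1}(\bigcup_\gamma\gamma U)\) is a
finite disjoint union of smooth closed \(b\)-disks in the interior of \(\D^b\).
The map \(\delta\) takes each such disk \(\Delta\) diffeomorphically onto a fiber
\(\gamma\iota(\{x\}\times\D^b)\). Let \(\varepsilon(\Delta)=\pm1\) be the
orientation sign of the resulting coordinate \(y:\Delta\to\D^b\).

The maps \(\rho_1f\delta\) and \(\rho_1\delta\) agree outside these disks. So
\(\lambda(f)=\lambda(f)-\lambda(\Id)\) is the sum, over all \(\Delta\), of the
classes obtained by gluing the two restrictions to \(\Delta\) along
\(\partial\Delta\). In the coordinate \(y\), these restrictions are the
compositions of \(\rho_1\gamma\iota\) with
\[
        y\mapsto(\alpha(y)x,y)\qquad\text{and}\qquad y\mapsto(x,y).
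\]
The last two maps glue to the class \(\theta\) in
\(\pi_b(S^j\times\D^b)=\pi_b(S^j)\). Thus \(\Delta\) contributes
\(\varepsilon(\Delta)(\rho_1\gamma s)_*\theta\).

For fixed \(\gamma\), the numbers \(\varepsilon(\Delta)\) are, up to one common
sign, the local intersection signs of \(\gamma s\) with \(D^\circ\). By
\eqref{intersection},
\begin{equation}\label{twist-sum}
        \lambda(f)=\sum_{\gamma\in\Gamma}\pm\,d_0(\gamma s)\,
        (\rho_1\gamma s)_*\theta .
\end{equation}
By \eqref{permute}, \eqref{transport} and Lemma~\ref{lem-tube}(2), we have
\(d_0(\gamma s)=0\) unless \(\gamma\in\{\Id,A_0\}\). For the same reason,
\(\rho_1\gamma s:S^j\to S^j\) has degree zero, and so is null-homotopic, unless
\(\gamma\in\{\Id,A_1\}\). Only \(\gamma=\Id\) remains in \eqref{twist-sum}, and
for this term both degrees equal one.
\end{proof}

\subsection{The middle-dimensional case}

When \(b=j\), general position no longer separates the translates of a
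\(j\)-sphere in \(X\). It does separate them in \(X\times[0,1]\). We therefore
construct an \(h\)-cobordism first and obtain the map from (T2).

\begin{proposition}\label{prop-middle}
In the real case with \(b=j\in\{2,3\}\), there is an orientation-preserving
admissible map \(f\) with
\[
        \lambda(f)=\pm4\in\pi_j(S^j)=\Z.
\]
If \(j=3\), it is a diffeomorphism of \(\Omega\).
\end{proposition}

\begin{proof}
Let \(I=[0,1]\) and \(V=\{(u,v)\in S:|u|<1/10\}\), and put
\[
        \widetilde N=\Omega\setminus\bigcup_{k\in\Z}T_kV,\qquad
        N=\widetilde N/\Gamma.
\]
The sets \(T_kV\) are tubular neighborhoods of the \(C_k\) with disjoint
closures. Since \(\Omega\) is simply connected and the \(C_k\) have codimension
at least three, \(\widetilde N\) is simply connected. Thus \(N\) is a compact
smooth \(2j\)-manifold with boundary, and \(\pi_1N=\Gamma\).

We extend \(d_k\) to cycles in \(\widetilde N\times I\) by projection. Linking
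numbers of disjoint \(j\)-cycles are taken in \(S\times\R\). They are well
defined because \(H_j(S)=H_{j+1}(S)=0\).

\smallskip
\noindent\emph{Step 1: the spheres.}
On \(S\setminus C_0\) use the coordinates \((x,v)\), where \(x=u/|u|\). In these
coordinates \(A(x,v)=(-x,v)\). Write \(x=(x',x'')\in\R^j\times\R\), and choose
\(v_0\) with \(1-|v_0|^2=(3/20)^2\). For small \(\varepsilon>0\) the embeddings
\[
        a^\pm(x)=\Bigl(x,\ v_0+\varepsilon x',\
        \tfrac12\pm\bigl(\tfrac14+\varepsilon x''\bigr)\Bigr),
        \qquad x\in S^j,
\]
take values in \(\{1/10<|u|<1/5\}\times(0,1)\). On this set \(|h|<1/2\). The four
spheres \(a^\pm,Aa^\pm\) are disjoint.

The reflection \(t\mapsto1-t\) reverses orientation and takes the pair
\((a^+,Aa^+)\) to \((a^-,Aa^-)\). These two pairs therefore have opposite linking
numbers. Cycles on opposite sides of \(S\times\{1/2\}\) do not link. Hence the
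cycle \(a=a^++a^-\) satisfies
\[
        \lk(a,Aa)=0,\qquad d_0(a)=2,\qquad d_k(a)=0\quad(k\ne0).
\]
The last equality holds because \(\rho_k\) is not onto on \(\{|u|<1/5\}\) when
\(k\ne0\). Cycles separated by a level set of \(h\) do not link either, since
each side is contractible. It follows that any two distinct members of the
family \(\{\gamma T_ia:\gamma\in\Gamma,\ i=0,1\}\) have linking number zero.

Choose a small ball in the interior of \(\widetilde N\times I\) which misses this
family and its own translates. In it take two \(j\)-spheres \(c_0,c_1\) with
linking number one. For \(i=0,1\), join \(T_ia^+\), \(T_ia^-\) and \(c_i\) by two
thin tubes, respecting orientations, to form an embedded sphere \(s_i\). By
general position, the four guiding arcs can be chosen to project to disjoint
embedded arcs in \(N\times I\) whose interiors miss all the projected spheres.
Then
\[
        \mathcal S=\{\gamma s_i:\gamma\in\Gamma,\ i=0,1\}
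\]
is a locally finite family of disjoint spheres, and \(s_i\) has the same linking
numbers and degrees as \(T_ia+c_i\). Put \((\gamma s_i)^*=\gamma s_{1-i}\). For
distinct \(s,s'\in\mathcal S\) we obtain
\begin{equation}\label{link-matrix}
        \lk(s,s')=\begin{cases}\pm1,&s'=s^*,\\0,&\text{otherwise},\end{cases}
        \qquad
        d_k(\gamma s_i)=\begin{cases}\pm2,&\gamma C_i=C_k,\\
        0,&\text{otherwise}.\end{cases}
\end{equation}

The normal bundle of \(s_i\) is stably trivial of rank \(j+1\), hence trivial.
Frame it so that a parallel copy has linking number zero with \(s_i\). For
\(j=2\) every framing has this property: linking is skew-symmetric, and the
push-offs in opposite constant directions are homotopic in the complement of
\(s_i\). For \(j=3\), changing the framing by a map of \(S^3\) to the unit
quaternions changes this linking number by the degree of the map, up to sign, so
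we can make it zero. Transport the framings by \(\Gamma\), and denote the
parallel copy of \(s\) by \(\ell_s\).

\smallskip
\noindent\emph{Step 2: the cobordism.}
Remove thin open tubular neighborhoods of all \(s\in\mathcal S\) from
\(\widetilde N\times I\), equivariantly, and call the result \(Z\). Let
\(\widetilde W\) be obtained from \(Z\) by gluing in a copy of
\(\D^{j+1}\times S^j\) for each \(s\), so that \(\ell_s\) bounds a disk. This is
surgery on the framed spheres. They have codimension at least three, so \(Z\) and
\(\widetilde W\) are simply connected.

Let \(M\) be either end, \(\widetilde N\times\{0\}\) or
\(\widetilde N\times\{1\}\). The exact sequence of a triple gives
\(H_q(Z,M)\cong H_{q+1}(\widetilde N\times I,Z)\). By excision this group
vanishes unless \(q=j\) or \(q=2j\). For \(q=j\) it is free on the meridians of
the spheres, and the coordinates of a cycle are, up to sign, its linking numbers
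with them. For \(q=2j\) it is free on the boundaries of the tubular
neighborhoods.

Similarly, \(H_{q+1}(\widetilde W,Z)\) is non-zero only for these two values of
\(q\). Its generators are the disks bounded by the \(\ell_s\) when \(q=j\), and
the pieces \(\D^{j+1}\times S^j\) when \(q=2j\). The boundary map
\[
        H_{q+1}(\widetilde W,Z)\longrightarrow H_q(Z,M)
\]
takes a basis to a basis in both degrees. For \(q=j\) this follows from
\eqref{link-matrix} and the choice of framings. Thus \(H_*(\widetilde W,M)=0\).
Therefore \(W=\widetilde W/\Gamma\) is an \(h\)-cobordism from \(N\) to \(N\), and
it is a product near \(\partial N\times I\).

Apply (T2) and lift. We get an equivariant homeomorphism
\(\Phi:\widetilde N\times I\to\widetilde W\) which is the identity on
\(\widetilde N\times\{0\}\) and on \(\partial\widetilde N\times I\). For \(j=3\)
we may take it to be a diffeomorphism equal to the identity near
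\(\partial\widetilde N\times I\). Define \(f\) on \(\widetilde N\) by
\(\Phi(x,1)=(f(x),1)\), and let \(f=\Id\) on each \(T_kV\). By
Lemma~\ref{lem-regular}, \(f\) is admissible. It preserves orientation because
it is the identity on an open set.

\smallskip
\noindent\emph{Step 3: the invariant.}
Define \(\chi:H_j(Z)\to\Z\) by
\[
        \chi(c)=d_1(c)-\sum_{s\in\mathcal S}d_1(s)\,\lk(s,s^*)\,\lk(c,s^*).
\]
Only \(s=s_1\) and \(s=A_1s_1\) contribute to the sum. By \eqref{link-matrix},
\(\chi(\ell_s)=0\) for every \(s\). Hence \(\chi\) descends to
\(H_j(\widetilde W)\), which is the quotient of \(H_j(Z)\) by the classes
\(\ell_s\).

Let \(D'=D\cap\widetilde N\); this is \(D\) with a collar removed. Consider the
cycles
\[
        c'=\bigl(f(D')-D'\bigr)\times\{1\},\qquad c''=\partial(D'\times I).
\]
Since \(c'\) bounds in \(S\times\{1\}\), it links no member of \(\mathcal S\).
Therefore \(\chi(c')=d_1(c')=\lambda(f)\).

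Since \(c''\) bounds in \(\widetilde N\times I\), we have \(d_1(c'')=0\). By
\eqref{intersection}, \(\lk(c'',s)=\pm d_0(s)\) for \(s\in\mathcal S\). Now
\(d_0(s_0)=\pm2\) and \(d_0(A_1s_0)=0\), so \(\chi(c'')=\pm4\). Finally, one of
the cycles \(c''\pm c'\) is the boundary of \(\Phi(D'\times I)\) in
\(\widetilde W\). Hence \(\lambda(f)=\pm4\).
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Take \(j=2\) and \(b=m-3>j\), and let \(f\) be the twist \eqref{twist}. It has
the stated regularity, and \(\lambda(f)\ne0\) by Proposition~\ref{prop-twist}.
Proposition~\ref{prop-obstruction} gives assertion (2).

To make \(\Gamma\) orientation-preserving, take \(j=3\) and \(b=m-4\). For
\(m\ge8\) use the twist again. For \(m=7\) use Proposition~\ref{prop-middle} and
Lemma~\ref{lem-regular}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-complex}]
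For \(\B^5_\R\) use Proposition~\ref{prop-middle} with \(b=j=2\). For \(\B^n\)
with \(n\ge4\) we have \(j=3\) and \(b=2n-4>j\), so
Proposition~\ref{prop-twist} applies. In both cases
Proposition~\ref{prop-obstruction} finishes the proof.
\end{proof}

\section{Inequivalent groups and stability}

In this section \(\B=\B^m_\R\) with \(m\ge6\), \(j=2\), and \(f\) is the twist
\eqref{twist}.

\subsection{Construction of the two groups}

We enlarge \(\Gamma\) by small reflection groups of distinct orders. They will
accumulate on \(D\) in one enlargement and on \(f(D)\) in the other. This will
force a conjugacy of the closed ball to agree with \(f\) on \(D\), after
normalization.

The translates of the slab \(\{0<h<1\}\) under \(\Gamma\) are disjoint, and its
closure contains \(D\). In the slab choose pairwise disjoint closed round caps
\(K_i\), \(i\ge2\), with radii tending to zero, whose centers \(x_i\) accumulate
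exactly on \(D\).

\begin{lemma}[Straightening on small caps]\label{lem-straighten}
There is a bi-Lipschitz homeomorphism \(g\) of \(S\) which commutes with
\(\Gamma\), satisfies \(g(K_i)=f(K_i)\), and agrees with a rotation \(R_i\) on a
smaller concentric cap \(K_i'\subset K_i\), for every \(i\).
\end{lemma}

\begin{proof}
In oriented normal coordinates at \(x_i\) and \(f(x_i)\) we have
\(f(y)=L_iy+O(|y|^2)\). The matrices \(L_i\) lie in a compact subset of
\(GL^+(m-1,\R)\). Cutting off the error term on a ball of radius \(\varepsilon\)
changes the differential by \(O(\varepsilon)\) and makes the map linear for
\(|y|\le\varepsilon/2\).

Choose smooth paths \(L_i(t)\) in a compact subset of \(GL^+(m-1,\R)\)
independent of \(i\), equal to the identity for \(t\le0\) and to \(L_i\) for
\(t\ge1\). On \(|y|\le\varepsilon/2\) replace the map by
\[
        y\longmapsto L_i\bigl(1+\varepsilon\log(2|y|/\varepsilon)\bigr)\,y.
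\]
Its differential is within \(O(\varepsilon)\) of a point of the path. Near
\(y=0\) it is the identity in these coordinates, and so is a rotation of \(S\).

Taking \(\varepsilon\) small, depending on \(i\), we get bounds for the
differential and its inverse that are independent of \(i\). The modified map is
a local homeomorphism of the sphere, hence a homeomorphism. It equals \(f\)
outside \(K_i\), so it maps \(K_i\) onto \(f(K_i)\).

Make the conjugate modification on each \(\gamma K_i\), one cap at a time. By
\eqref{distortion} the resulting maps are uniformly bi-Lipschitz. They converge
uniformly, since the diameters of the caps tend to zero. Let \(g\) be the limit.
\end{proof}

Choose a cap \(K_i''\subset K_i'\) so that the ring between them is M\"obius
equivalent to \(\{1<|y|<2\}\). Let \(G_i\) be a dihedral group of order \(2i\),
generated by reflections in two spheres meeting at angle \(\pi/i\), such that
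\(S\setminus\inte K_i''\) lies in one open chamber of \(G_i\). Such a group is
obtained from a linear dihedral group by a M\"obius conjugation.

For \(\nu=(\gamma,i)\) put
\[
        K_\nu=\gamma K_i',\qquad G_\nu=\gamma G_i\gamma^{-1},\qquad
        R_\nu=\gamma R_i\gamma^{-1},\qquad G_\nu'=R_\nu G_\nu R_\nu^{-1}.
\]
Thus \(g=R_\nu\) on \(K_\nu\). The caps \(K_\nu\) are disjoint, and their
diameters tend to zero.

Let \(\Pi\subset\B\) be the intersection of the distinguished closed chambers of
all the \(G_\nu\). Its walls are locally finite in \(\B\). Two walls meet only
when they belong to the same \(G_\nu\), and then at angle \(\pi/i\). By
Poincar\'e's theorem for Coxeter polyhedra \cite{VS}, the groups \(G_\nu\)
generate a discrete group \(\mathcal W\) with strict fundamental polyhedron
\(\Pi\), and \(\mathcal W\) is their free product. The stabilizer in
\(\mathcal W\) of a point of \(\Pi\) either has order at most two or is one of
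the \(G_\nu\). In the same way the \(G'_\nu\) generate a group \(\mathcal W'\)
with fundamental polyhedron \(\Pi'\).

The group \(\Gamma\) preserves both polyhedra. Hence
\[
        \Gamma_1=\mathcal W\rtimes\Gamma,\qquad
        \Gamma_2=\mathcal W'\rtimes\Gamma
\]
are discrete M\"obius groups, and \(\Gamma\) is the stabilizer of \(\Pi\) in the
first and of \(\Pi'\) in the second. Let \(\phi:\Gamma_1\to\Gamma_2\) be the
isomorphism which is the identity on \(\Gamma\) and is conjugation by \(R_\nu\)
on \(G_\nu\).

\begin{lemma}[Conjugacy on the sphere]\label{lem-conjugacy}
There is a quasiconformal map \(\psi\) of \(S\) with
\(\psi\gamma=\phi(\gamma)\psi\) for all \(\gamma\in\Gamma_1\).
\end{lemma}

\begin{proof}
We use the standard method of repeated reflection; compare \cite{BKM}. For a
reduced word \(w=w'a\) in the free product \(\mathcal W\), with last letter
\(a\in G_\nu\setminus\{\Id\}\), define the cap
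\[
        Q_w=w(S\setminus\inte K_\nu).
\]
Then \(Q_w\subset w'K_\nu\subset Q_{w'}\), where \(Q_{\Id}=S\). Caps belonging to
different words of the same length are disjoint. By the choice of \(K_i''\), a
ring of fixed modulus inside \(w'K_\nu\) surrounds \(Q_w\). Hence every infinite
nested chain of these caps shrinks to a point.

List the non-trivial words so that each follows its prefixes. Starting from
\(g\), successively redefine the map on \(Q_w\) to be \(\phi(w)gw^{-1}\). Just
before this step, the map on \(Q_w\) is
\[
        \phi(w')R_\nu w'^{-1}=\phi(w)R_\nu w^{-1}.
\]
Since \(g=R_\nu\) on \(K_\nu\), the old and new maps agree on \(\partial Q_w\) and
give the same image of \(Q_w\). Round spheres are removable for quasiconformal
homeomorphisms, so every map in the sequence has dilatation at most that of
\(g\). All of them agree with \(g\) on
\[
        O=S\setminus\bigcup_\nu\ \bigcup_{a\in G_\nu\setminus\{\Id\}}Q_a,
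\]
which has non-empty interior. By compactness \cite{Vaisala}, a subsequence
converges uniformly to a quasiconformal map \(\psi\).

We claim that
\begin{equation}\label{psi}
        \psi(wx)=\phi(w)g(x)\qquad(w\in\mathcal W,\ x\in O).
\end{equation}
This is clear for \(w=\Id\). Let \(w=w'a\) be as above. If
\(x\notin\inte K_\nu\), then \(wx\) lies in \(Q_w\) and in no cap of a longer
word, so \eqref{psi} holds by construction. Otherwise \(x\) lies in the
\(G_\nu\)-invariant set \(O\cap\inte K_\nu\), on which \(g=R_\nu\). The previous
case, applied to \(w'\) and \(ax\), then gives \eqref{psi}.

A point outside \(\mathcal WO\) lies in an infinite nested chain of caps, and
every cap meets \(\mathcal WO\). So \(\mathcal WO\) is dense. Since \(O\) is
\(\Gamma\)-invariant and \(g\) commutes with \(\Gamma\), the lemma follows from
\eqref{psi} by continuity.
\end{proof}

\subsection{Failure of conjugacy on the ball}

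\begin{proof}[Proof of Theorem~\ref{thm-groups}]
By Lemma~\ref{lem-conjugacy} the groups are quasiconformally conjugate on \(S\).
Suppose that a homeomorphism \(\Psi\) of \(\overline\B\) satisfies
\(\Psi\Gamma_1\Psi^{-1}=\Gamma_2\).

Every reflection in \(\Gamma_1\) belongs to \(\mathcal W\). Otherwise its mirror
would meet the interior of some chamber \(w\Pi\). The reflection would then lie
in the stabilizer \(w\Gamma w^{-1}\) of that chamber, but \(\Gamma\) contains no
reflections. The same applies to \(\Gamma_2\). Reflections are recognized by the
dimension of their fixed sets. Hence \(\Psi\) conjugates \(\mathcal W\) to
\(\mathcal W'\) and takes chambers to chambers.

After composing with an element of \(\mathcal W'\), we may assume that
\(\Psi\Pi=\Pi'\). Then \(\Psi\Gamma\Psi^{-1}=\Gamma\). In particular, \(\Psi\)
preserves \(\Omega\) and permutes the disks \(P_k\).

The group \(\Psi G_i\Psi^{-1}\) is the stabilizer in \(\mathcal W'\) of a point of
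\(\Pi'\), and it has order \(2i\). So it equals \(G'_{(\gamma_i,i)}\) for some
\(\gamma_i\in\Gamma\). If \(y_i\in K_i'\) is fixed by \(G_i\), it follows that
\[
        \gamma_i^{-1}\Psi(y_i)\in g(K_i')\subset f(K_i).
\]
Given \(x\in D\), pass to a subsequence along which \(x_i\to x\). Then
\(\Psi(y_i)\to\Psi(x)\) and \(\gamma_i^{-1}\Psi(y_i)\to f(x)\). Both limits lie in
\(\Omega\), so proper discontinuity gives \(\Psi(x)\in\Gamma f(x)\).

On the connected set \(D^\circ\), the maps \(\Psi\) and \(f\) are therefore two
lifts of the same map into \(X/\Gamma\). They differ by a single element of
\(\Gamma\). Composing with its inverse, we may assume that \(\Psi=f\) on \(D\).

Now \(\Psi\) fixes \(C_0\), so \(\Psi P_0=P_0\), and \(\Psi^{-1}P_1=P_k\) for some
\(k\ne0\). By \eqref{half-ball}, \(\Psi(H)\) misses \(P_1\).
Proposition~\ref{prop-obstruction}(1) gives \(\lambda(f)=0\), contrary to
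Proposition~\ref{prop-twist}.

Finally, a quasiconformal or bi-Lipschitz equivalence of the orbifolds would lift
to a quasiconformal conjugacy of hyperbolic space. Such a map extends to a
homeomorphism of the closed ball \cite{Vaisala}, which we have just excluded.
\end{proof}

\subsection{Stability of the obstruction}

Equivariant extensions of \(f\) cannot even be approximated by homeomorphisms,
whether or not the approximating maps are equivariant.

\begin{proposition}\label{prop-stable}
There is \(r>0\) such that
\[
        \sup_{\overline\B}|G-F|\ge r
\]
for every extension \(F\) of \(f\) commuting with \(\Gamma\) and every
homeomorphism \(G\) of \(\overline\B\).
\end{proposition}

\begin{proof}
The compact set \(P_0\cup f(D)\cup f(\Sigma)\) misses \(P_1\). Choose \(r>0\) so
that \(|u-p_1|\ge3r\) on this set and \(3r<1-|p_1|\). Let
\[
        Y=\{(u,v)\in\overline\B:|u-p_1|\ge2r\}.
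\]
Shrinking \(v\) to zero and then moving \(u\) toward \(p_1\) deformation retracts
\(Y\) onto a \(j\)-sphere.

Suppose that \(|G-F|<r\) everywhere. Since \(F(P_0)\subset P_0\), the map \(F\)
takes \(\partial H\cup\Sigma\) into \(\{|u-p_1|\ge3r\}\). On this set \(G\) and
\(F\) are therefore homotopic in \(Y\), along straight segments. The map
\(\rho_1F|_{\partial H}\) represents \(\pm\lambda(f)\ne0\). Hence
\(G|_{\partial H}\) is not null-homotopic in \(Y\).

Since \(F(P_1)\subset P_1\), the set \(G(P_1)\) misses \(Y\). Thus
\(\sigma=\rho_1G^{-1}:Y\to S^j\) is defined. The composition
\(\sigma G|_\Sigma=\rho_1|_\Sigma\) has degree one, so \(\sigma\) is onto on
\(H_j\). As \(Y\simeq S^j\), it is a homotopy equivalence. It follows that
\(\sigma G|_{\partial H}=\rho_1|_{\partial H}\) is not null-homotopic. But this map
extends over \(H\) by \eqref{half-ball}, a contradiction.
\end{proof}

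\begin{proof}[Proof of Theorem~\ref{thm-smooth}]
Enumerate \(\Gamma\). Let \(f_k\) equal \(f\) on the first \(k\) of the sets
\(\gamma U\), and the identity elsewhere. These maps are smooth diffeomorphisms
of \(S\). They are uniformly bi-Lipschitz, because \(df\) and \(d(f^{-1})\) are
bounded. They converge uniformly to \(f\), because the diameters of the sets
\(\gamma U\) tend to zero.

If the theorem were false, there would be smooth diffeomorphisms \(g_k\),
arbitrarily \(C^1\)-close to \(f_k\), with \(E(g_k)\) injective. We may choose them
uniformly bi-Lipschitz and converging uniformly to \(f\). An extension of a
boundary homeomorphism is onto, by degree theory, so each \(E(g_k)\) is a
homeomorphism of \(\overline\B\). By hypothesis these converge uniformly to
\(E(f)\), which commutes with \(\Gamma\) by naturality. This contradicts
Proposition~\ref{prop-stable}.
\end{proof}

\subsection*{Concluding remarks}

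In the dimensions treated here, naturality itself forces the loss of
injectivity, whichever construction is used. For \(m\ge6\), the smallness
assumption in Tukia's equivariant extension theorem therefore cannot be dropped.

The equivariant quasiconformal extension problem in \(\B^m_\R\) has a positive
answer for \(m\le3\) and a negative one for \(m\ge6\). We do not decide it for
\(m=4\) or \(m=5\). For \(m=5\), a negative answer would follow if the
five-dimensional \(h\)-cobordism in Proposition~\ref{prop-middle} were a smooth
product.

Two further cases are not covered. The invariant uses fixed points, so it says
nothing about the equivariant problem restricted to torsion-free groups. Also,
the twists in the complex ball are not constructed to be contact maps.
Theorem~\ref{thm-complex} therefore leaves open whether a natural homeomorphic
extension exists on the smaller class of CR-quasisymmetric maps.

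\end{document}
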